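\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Null}{Null}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\title{On the existence of minimal models for regular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 37F75}
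\keywords{Foliations, Minimal models, Local volumes.}

\begin{document}

\begin{abstract}
We prove that a regular foliation of any rank on a complex projective manifold has a minimal model whenever its canonical class is pseudo-effective. More generally, the MMP with scaling of an ample divisor terminates for foliations that are locally families of klt pairs. For purely transcendental foliations of this kind, we also bound the Cartier index along every MMP.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A foliation $\cF$ with mild singularities and pseudo-effective canonical class is expected to have a minimal model, on which $K_\cF$ is nef. For the foliation with a single leaf, this is the classical minimal model conjecture. It was recently proved together with abundance \cite{OAI26,HJL26}. The leaves of a general foliation are not algebraic, so that theorem cannot be applied to them.

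The foliated minimal model program (MMP) has been developed on threefolds \cite{Spi20,CS21,CS25b} and for algebraically integrable foliations \cite{ACSS21,CHLX23}. In arbitrary dimension, Cascini and Spicer \cite[Theorem 1.1]{CS26} treated regular foliations of co-rank one. They obtained a minimal model when $K_\cF$ is big, and a Mori fiber space when $K_\cF$ is not pseudo-effective. Bigness is a serious restriction for regular foliations. It fails for linear foliations on abelian varieties, for suspensions, and for the tautological foliations on quotients of polydiscs.

Our main result removes the bigness assumption and holds in every rank. We call $(X,\cF,B)$ \emph{leafwise klt} if $\cF$ is locally induced by a flat holomorphic map to $\C^q$ whose log fibers are klt; see Definition~\ref{def:lk}. A regular foliation on a manifold, with $B=0$, is leafwise klt.

\begin{theorem}\label{thm:main}
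Let $(X,\cF,B)$ be a leafwise klt triple of any rank, with $X$ projective and $\Q$-factorial, and let $A$ be an ample $\Q$-divisor. Then we may run a $(K_\cF+B)$-MMP with scaling of $A$, and every such MMP terminates. If $K_\cF+B$ is pseudo-effective, the output is a minimal model. Otherwise it is a Mori fiber space whose fibers are tangent to the foliation.
\end{theorem}

Theorem~\ref{thm:main} contains the existence of minimal models for varieties, as one sees by taking a product. We use the good minimal model theorem of the preprints \cite{OAI26,HJL26}, but only for the algebraic part of the general leaf. It is not needed when $\cF$ is purely transcendental, that is, when no positive-dimensional subvariety through a general point is tangent to $\cF$.

We outline the proof. As in \cite{CS26}, each step of the MMP is a step of a $(K_X+B)$-MMP, because the contracted curves are tangent to $\cF$. To prove tangency, we enlarge a subvariety to an invariant analytic space and apply adjunction there. This device is used in rank one in \cite{CS25a,Li26}; we combine it with Kawamata's subadjunction method \cite{Kaw98}.

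The main problem is termination, which we deduce from a bound on Cartier indices. For other uses of such bounds in the MMP with scaling, see \cite{Mor21,HW26}. Han, Qi and Zhuang \cite{HQZ25} bound the index in the general type case, using the sections of a big divisor to bound local volumes from below. Our observation is that transcendence of the leaves can replace bigness. Along a purely transcendental foliation, an arbitrarily small ample class generates jets of arbitrarily high order. The Wronskian of these jets lies in a bounded class, so it controls orders of vanishing at \emph{every} point. Local first integrals, which survive each step of the MMP, supply the transverse directions. The algebraic directions are handled by the canonical bundle formula.

In the purely transcendental case, this estimate does not depend on the choice of extremal rays. It gives the following analogue of the index bound of \cite{HQZ25}, with no positivity assumption.

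\begin{theorem}\label{thm:index}
Let $(X,\cF,B)$ be as in Theorem~\ref{thm:main}, with $\cF$ purely transcendental. There is an integer $I>0$ such that, for every finite sequence $X\dashrightarrow X'$ of divisorial contractions and flips of a $(K_\cF+B)$-MMP and every Weil divisor $D$ on $X'$, the divisor $ID$ is Cartier.
\end{theorem}

\section{Preliminaries}

We work over $\C$ and follow \cite{KM98,BCHM10}. For resolutions, adjunction and dlt blow-ups of analytic spaces we refer to \cite{Fuj22}. The letter $C$, when it is not a curve, denotes a positive constant that may increase from line to line.

\subsection{Divisors and valuations}
A \emph{valuation} is $v=\ord_E$ for a prime divisor $E$ over the given variety. For a $\Q$-effective $\Q$-Cartier divisor $D$, put
\[
\sigma_v(D)=\inf\{v(\Delta)\mid 0\le\Delta\sim_\Q D\}.
\]
This function is convex and homogeneous, and it vanishes on nef and big divisors.

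Let $Y$ be smooth and projective, and let $a_Y(v)\geq1$ be the log discrepancy of $v$. For a holomorphic germ $\varphi$ at a point $y$ of the center of $v$, we have
\begin{equation}\label{eq:izumi}
v(\varphi)\le a_Y(v)\ord_y\varphi .
\end{equation}
Also, the multiplicities of an effective divisor are at most its degree in a projective embedding. For $D$ big, the asymptotic multiplier ideal satisfies
\begin{equation}\label{eq:mult}
\sigma_v(D)-a_Y(v)\le v(\cJ(\|D\|))\le\sigma_v(D).
\end{equation}
It equals $\cJ(\Delta)$ for some $0\le\Delta\sim_\Q D$, and then $v(\Delta)\le\sigma_v(D)+a_Y(v)$ for all $v$. See \cite[Chapters 9 and 11]{Laz04}.

Let $x$ be a closed point of an $n$-dimensional klt pair $(X,B)$. For $v$ centered at $x$, put
\[
\vol(v)=\lim_{k\to\infty}\frac{n!}{k^n}\dim\cO_{X,x}/\{\varphi\mid v(\varphi)\ge k\}.
\]
The \emph{local volume} $\widehat{\vol}(x,X,B)$ is the infimum of $a_{X,B}(v)^n\vol(v)$ over such $v$ \cite{LX20}. By \cite[Corollary 1.4]{XZ21}, every $\Q$-Cartier Weil divisor has Cartier index at most $n^n/\widehat{\vol}(x,X,B)$ at $x$.

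\subsection{Models}
Let $X\dashrightarrow X'$ be a birational contraction of $\Q$-factorial projective varieties. If $D'$ is the pushforward of $D$, put $e_v(D)=v(D)-v(D')$. This is linear in $D$ and depends only on the $\Q$-linear equivalence class. If $D$ is ample, then $e_v(D)\le0$. If the map is $D$-nonpositive and $D'$ is nef and big, then $e_v(D)=\sigma_v(D)$.

The following result is used only in Section~\ref{sec:alg}.

\begin{theorem}[\cite{OAI26,HJL26}]\label{thm:good}
Let $(Y,\Delta)$ be a klt pair, projective over a quasi-projective variety $T$. If $K_Y+\Delta$ is pseudo-effective over $T$, then $(Y,\Delta)$ has a good minimal model over $T$.
\end{theorem}

\subsection{Foliations}
Every foliation $\cG$ on a projective variety $Y$ is the pullback of a purely transcendental foliation $\cH$ by a rational map $p:Y\dashrightarrow T$ with connected fibers. The foliation $\cG_a$ induced by $p$ is the \emph{algebraic part} of $\cG$. By \cite[Theorem 1.1]{CP19}, $K_\cH$ is pseudo-effective. On an equidimensional model, $K_\cG-K_{\cG_a}-p^*K_\cH$ is effective. Hence $K_\cG-K_{\cG_a}$ is pseudo-effective on $Y$.

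\begin{lemma}\label{lem:CP}
Assume that $Y$ is smooth and that $p$ is a morphism with general fiber $\Phi$. Let $\Delta\ge0$ and $M$ be $\Q$-divisors, with $M$ nef. If $(\Phi,\Delta|_\Phi)$ is lc and $K_\Phi+(\Delta+M)|_\Phi$ is pseudo-effective, then $K_\cG+\Delta+M$ is pseudo-effective.
\end{lemma}

\begin{proof}
After adding a small ample divisor, we may absorb $M$ into $\Delta$. Then $K_{\cG_a}+\Delta$ is pseudo-effective by weak positivity \cite[Theorem 3.4]{CP19}, \cite[Section 4]{Dru17}. Add $K_\cG-K_{\cG_a}$.
\end{proof}

\subsection{Leafwise klt triples}
Throughout, $\cF$ is a foliation of rank $r$ and co-rank $q$ on a projective $\Q$-factorial variety $X$ of dimension $n$, with $r,q>0$. The boundary $B$ is an effective $\Q$-divisor, and $K=K_\cF+B$.

\begin{definition}\label{def:lk}
The triple $(X,\cF,B)$ is \emph{leafwise klt} if every point has an analytic neighborhood $U$ with a flat holomorphic map $g:U\to\C^q$ inducing $\cF$, such that each fiber $U_s$ is normal, has no component in $\Supp B$, and $(U_s,B|_{U_s})$ is klt. We call $g$ a \emph{chart}, and we write $(X_x,B_x)$ for the germ at $x$ of the log fiber through $x$. A subvariety is \emph{tangent} to $\cF$ if the charts are locally constant on it.
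\end{definition}

From now on $(X,\cF,B)$ is leafwise klt. A first integral at $x$ is a function of $g$ near the connected smooth locus of $X_x$, hence near $x$. So two charts at $x$ differ by a biholomorphism of the target. It follows that
\[
K_\cF=K_X+N,
\]
where $N$ is a Cartier divisor whose transition functions are constant on the fibers. In particular, $N$ has degree zero on every tangent curve.

Let $S\to\C^q$ be a holomorphic map from a manifold, and let $\Gamma=U\times_{\C^q}S$. Then $K_{\Gamma/S}+B_\Gamma$ is the pullback of $K$. By inversion of adjunction, $(\Gamma,B_\Gamma)$ is klt. Adding the pullback of a reduced snc divisor on $S$ gives a dlt pair, whose lc centers are the components of the preimages of the strata. In particular, $(X,B)$ is klt.

\begin{lemma}\label{lem:res}
On a log resolution $\pi:X'\to X$ we may write $K_{\cF'}+B'=\pi^*K+E_0$. Here $E_0\ge0$ is exceptional, and $B'\ge0$ is an snc divisor with non-invariant components and coefficients $<1$.
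\end{lemma}

\begin{proof}
Near a general point of a prime divisor $D\subset X'$, the foliation $\cF'$ is given by a submersion $s$ onto a polydisc $S$. The map $g\circ\pi$ factors through $s$, and $(\pi,s)$ is a generically \'etale map to $\Gamma$. Since $(\Gamma,B_\Gamma)$ is klt, the discrepancy of $D$ is $>-1$. If $D=\{s_1=0\}$ is invariant, it is $\ge0$, because $(\Gamma,B_\Gamma+\{s_1=0\})$ is lc.
\end{proof}

\section{Extremal contractions}

Let $\fa\subset\cO_X$ be an ideal, possibly zero. For $x\in V(\fa)$, let $c(x)$ be the log canonical threshold of $\fa$ on $(X_x,B_x)$. Let $C_x$ be the minimal lc center at $x$ for this threshold, and let $d(x)=\dim C_x$. If $\fa$ vanishes on $X_x$, put $c(x)=0$ and $C_x=X_x$. We order the pairs $(c,d)$ lexicographically.

\begin{lemma}\label{lem:strata}
The function $(c,d)$ is constructible on $V(\fa)$. If $W$ is a component of the closure of a level set, then $W\cap X_x=C_x$ for general $x\in W$.
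\end{lemma}

\begin{proof}
Let $W'$ be a resolution of a subvariety of $V(\fa)$. The equations $g(y)=g(w)$ define an analytic germ $\mathcal L\subset X\times W'$ along the graph of $W'\to X$. Its fibers over $W'$ are the germs $X_w$. Unless $\fa$ vanishes on $\mathcal L$, take a log resolution of $(\mathcal L,B,\fa)$. Remove from the graph the images of the strata that do not contain it, and the images of the critical loci of all strata over $W'$. By the theorems of Sard and Chow, a dense Zariski open subset remains. There the resolution restricts to a log resolution of each fiber, so $(c,d)$ is constant. Noetherian induction gives constructibility.

Near $x$, the points of $X_x$ at which $(c,d)$ has the same value as at $x$ are exactly the points of $C_x$. This proves the second assertion.
\end{proof}

Fix such a component $W$, with generic value $(c,d)$. The charts induce a foliation $\cF_W$ of rank $d$ on its normalization $W^\nu$. Let $W^\circ\subset W^\nu$ be the locus where $W^\nu$ is smooth and $\cF_W$ is regular. Its complement has codimension at least two. Let $L$ be a Cartier divisor such that $\fa\otimes\cO_X(L)$ is generated by global sections $s_i$.

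\begin{lemma}\label{lem:subadj}
The $\Q$-line bundle $M_W=(K+cL)|_{W^\circ}-K_{\cF_W}$ has a singular metric with plurisubharmonic weights $\psi$.

Moreover, let $e:W'\to W$ be a resolution, and regard $e^{-\psi}$ as a density on the leaves of $\cF_{W'}$. The following holds for almost every plaque $\Lambda$ in the regular locus of $\cF_{W'}$. If $w\in\Lambda$, if the value at $e(w)$ is at least $(c,d)$, and if $\varphi\ne0$ is holomorphic on $\Lambda$, then $|\varphi|^{-2\delta}e^{-\psi}$ is integrable on $\Lambda$ near $w$ for small $\delta>0$.
\end{lemma}

\begin{proof}
Let $\eta$ be a local frame of $K+cL$, and let $x\in W$ be general. Pull back the volume form $|\eta|^2/(\sum|s_i|^2)^c$ to a log resolution of $X_x$. Take its residue on a minimal stratum $E$ of the divisors of coefficient one; if $c=0$, then $E$ is the whole resolution. This residue has klt singularities, so its pushforward is a volume form on $C_x=W\cap X_x$. Take the minimum over all $E$, and write it as $e^{-\psi}|\zeta|^2$ for a frame $\zeta$ of $K_{\cF_W}$. Minimal strata on different resolutions correspond crepant birationally; compare \cite[Theorem 4.45]{Kol13}. So $\psi$ defines a metric on $M_W$ almost everywhere.

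We check plurisubharmonicity on a small open set $V\subset W^\circ$. Let $V\to S$ be a submersion defining $\cF_W$. A chart restricted to $V$ factors through $S$, and we form $\Gamma=U\times_{\C^q}S$. The map $V\to\Gamma$ is the normalization of its image. At its general point, this image is a minimal lc center of $(\Gamma,B_\Gamma,\fa^c)$. On a log resolution of $\Gamma$, let $(E,\Delta_E)$ be a stratum which is minimal among those dominating this center, with its crepant sub-boundary. It has a projective morphism to $V$, with the following properties.
\begin{enumerate}
\item[(i)] On each component of a general fiber, $h^0(\lceil-\Delta_E\rceil)=1$.
\item[(ii)] Let $P$ be a prime divisor on the Stein factorization of $E\to V$, lying over $\{z_1=0\}$. Then some divisor over $E$ dominating $P$ has log discrepancy $a\le m$, where $m$ is the order of $z_1$ along it.
\end{enumerate}
Indeed, replace $\fa^c$ by a general divisor with small coefficients. This affects neither assertion. Both are then crepant birational invariants, and both are clear for an effective boundary. On a dlt blow-up \cite[Theorem 1.21]{Fuj22}, the corresponding stratum has effective boundary by adjunction.

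Let $J$ be the integral of the residue over a component of the fiber of $E\to V$. Locally on $V$, the line bundle $\lceil-\Delta_E\rceil-K_{E/V}$ is $\Q$-linearly equivalent to the sum of $\{\Delta_E\}$ and $c$ times the mobile part of $\fa$. So it has a semipositive metric. By (i), its adjoint direct image has rank one near a general point of $V$, and $J$ is the squared $L^2$ norm of a generator. Thus $-\log J$ is plurisubharmonic there, by the semipositivity of direct images \cite[Theorem 21.1]{HPS18}.

Now $\psi$ is the maximum of the functions $-\log J$, so it is plurisubharmonic outside a proper analytic subset of $V$. Integration near a general point of the divisor in (ii) gives $J\ge C^{-1}|z_1|^{2(a-m)}\ge C^{-1}$. Hence $\psi$ is bounded above near a general point of every divisor, and it extends plurisubharmonically to $V$.

For the last assertion, put $x=e(w)$. The pair $(X_x,B_x,\fa^c)$ is lc and has no lc center of dimension $<d$. The image of $\Lambda$ lies in an lc center of dimension $d$. So the strata used to define $\psi$ along $\Lambda$ are minimal over a whole neighborhood of $x$, and they are sub-klt there. Their residue measures have finite mass, also after multiplication by $|\varphi|^{-2\delta}$ for small $\delta$.
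\end{proof}

\begin{proposition}\label{prop:cone}
Every $K$-negative extremal ray $R$ of $\overline{NE}(X)$ satisfies $N\cdot R=0$. In particular, it is $(K_X+B)$-negative.
\end{proposition}

\begin{proof}
Extremal rays are limits of exposed rays. So we may assume that $R$ has a supporting function $H=K+A$, with $A$ an ample $\R$-divisor. If $H$ is not big, put $W=X$, $\fa=0$ and $L=0$. Otherwise, by \cite[Theorem 1.4]{Bir17}, $\Null H$ is the base locus of a Cartier divisor $L=m(H-A')$ with $A'$ ample. In that case let $\fa$ be the base ideal, and let $W$ be a component of $\Null H$.

Let $k=\dim W$, and let $\nu<k$ be the numerical dimension of $H|_W$. General complete intersection curves in $W^\nu$ lie in $W^\circ$. So Lemma~\ref{lem:subadj} and a limit give
\[
K_{\cF_W}\cdot H^\nu\cdot A^{k-\nu-1}\le(K+cL)|_{W^\nu}\cdot H^\nu\cdot A^{k-\nu-1}<0,
\]
while $H^{\nu+1}\cdot A^{k-\nu-1}\cdot W=0$. Under these two conditions, foliated bend and break \cite[Corollary 2.28]{Spi20} gives an $H$-trivial rational curve tangent to $\cF_W$. This curve spans $R$, and $N$ has degree zero on it.
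\end{proof}

Thus $R$ has a contraction $f:X\to Z$, and the flip exists if $f$ is small \cite{BCHM10}. The next proof adapts the argument of Araujo and Druel \cite{AD19} on the singularities of the algebraic leaves of a Fano foliation.

\begin{proposition}\label{prop:tangent}
Every fiber of $f$ is tangent to $\cF$.
\end{proposition}

\begin{proof}
Suppose that $f^{-1}(z)$ is not tangent. Take $\fa=\fm_z\cO_X$, with $L$ pulled back from $Z$. Let $(c,d)$ be the smallest value such that the closure of its level set has a non-tangent component $W$. Choose a resolution $e:W'\to W^\nu$ on which the algebraic part of $\cF_{W'}$ is a morphism $p:W'\to T$. Then $\dim T>0$. The points with a smaller value lie in finitely many tangent subvarieties, whose preimages cannot dominate $T$. So the value is at least $(c,d)$ along the general fiber $W'_t$.

The divisor $H=-e^*K$ is nef and big. Write $H\sim_\Q A'+p^*A_T+G$, with $A'$ and $A_T$ ample and $G\ge0$. By Lemma~\ref{lem:subadj} and Fubini's theorem, there is a rational $\delta\in(0,1)$ such that $|s_G|^{-2\delta}e^{-\psi}$ is locally integrable on $W'_t$ for a set of $t$ of positive measure.

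Since $W^\nu$ is normal, there is an $e$-exceptional divisor $E\ge0$ such that $\psi+\log|s_E|^2$ extends to a plurisubharmonic weight on $-H-K_{\cF_{W'}}+E$. Add the ample divisor $(1-\delta)H+\delta A'$ and apply Demailly's approximation theorem \cite{Dem92}. The approximating weights are no more singular than the given one. Taking a general member of the resulting linear system, we obtain
\[
0\le\Delta_0\sim_\Q-K_{\cF_{W'}}+E-\delta H+\delta A'
\]
such that $\Delta=\Delta_0-E+\delta G$ is sub-klt on the general fiber of $p$. Then
\[
K_{\cF_{W'}}+\Delta\sim_\Q-\delta p^*A_T .
\]
Replace $W'$ by a log resolution and $\Delta$ by its crepant pullback. The negative part $\Delta^-$ is exceptional over $W^\nu$. On the general fiber, the positive part $\Delta^+$ is klt, and $K_{W'_t}+\Delta^+\sim_\Q\Delta^-$. By Lemma~\ref{lem:CP}, $\Delta^--\delta p^*A_T$ is pseudo-effective. Its intersection with $H^{\dim W-1}$ is negative, a contradiction.
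\end{proof}

\begin{proposition}\label{prop:preserve}
Assume that $f$ is birational, and let $X^+$ be the divisorial contraction or the flip. Then $(X^+,\cF^+,B^+)$ is leafwise klt. Near each $z\in Z$ there is a holomorphic map to $\C^q$ whose pullbacks to $X$ and $X^+$ are charts.
\end{proposition}

\begin{proof}
The fiber $f^{-1}(z)$ of a klt extremal contraction is simply connected \cite{Tak03}. By Proposition~\ref{prop:tangent}, the germs of charts which vanish on this fiber form a locally constant sheaf on it. So there is a chart $g$ on a neighborhood of the fiber, and it descends to $Z$.

For $s\in\C^q$, let $D_j=\{g_j=s_j\}$. Over a neighborhood of $z$, the pair $(X,B+\sum D_j)$ is dlt, and $X\dashrightarrow X^+$ is negative for it. Hence $(X^+,B^++\sum D_j^+)$ is dlt, and its lc centers are birational transforms of lc centers on $X$. The components of $\bigcap D_j^+$ are therefore minimal lc centers of codimension $q$. They are disjoint and normal, and they are klt by adjunction. Since $X^+$ is Cohen--Macaulay, $g$ is flat on $X^+$ and its generically reduced fibers are reduced.
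\end{proof}

We can now run the MMP with scaling of $A$. Replacing $A$ by a multiple, assume that $A\pm2N$ are ample, and put
\[
D_t=tK+A .
\]
Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ be the steps. We use the same letters for a divisor and its pushforwards. Put $t_{-1}=0$, and let $t_i$ be the supremum of the $t$ such that $D_t$ is nef on $X_i$. By Proposition~\ref{prop:cone} and \cite{Kaw91}, each $K$-negative extremal ray contains a curve $C$ with $-K\cdot C\le2n$. So on $X_i$ the ratios $A\cdot C/(-K\cdot C)$ have bounded denominators. Hence, if $K$ is not nef, some $K$-negative extremal ray $R_i$ is $D_{t_i}$-trivial. The next step contracts any such ray.

\begin{proposition}\label{prop:finite}
If the MMP is infinite, then $t_i\to\infty$.
\end{proposition}

\begin{proof}
We claim that $D_t\pm2N$ are nef on $X_i$ for $t\in[t_{i-1},t_i]$. For $t=t_{i-1}$ this follows by induction, since $R_{i-1}$ is trivial for these divisors. Let $t>t_{i-1}$, and let $R$ be an extremal ray. If $K\cdot R\ge0$, the degrees on $R$ do not decrease with $t$. If $K\cdot R<0$, they equal $D_t\cdot R\ge0$ by Proposition~\ref{prop:cone}. This proves the claim.

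Suppose that $t_i\to t_\infty<\infty$. Choose $i$ and a rational $t\in(t_{i-1},t_i)$ with $t+1>t_\infty$. On $X_i$ the divisor $D_t$ is nef and big, and by the claim so is $D_t+N$. We have
\[
K_{X_i}+B+(D_t+N)=D_{t+1}.
\]
So the remaining steps form an MMP for a klt pair with big boundary, with scaling of a multiple of $D_t$. It terminates by \cite[Corollary 1.4.2]{BCHM10}, a contradiction.
\end{proof}

\section{Jets along the leaves}

We first show that ample divisors have infinite Seshadri constant along a purely transcendental foliation. The proof combines the differentiation method of \cite{EKL95} with a dimension count as in \cite{Bos01}.

\begin{lemma}\label{lem:jets}
Let $\cH$ be a purely transcendental foliation on a projective variety $T$, and let $A_T$ be very ample. Let $t\in T$ be very general, and let $\lambda$ be a positive integer. For all large $j$, the space $H^0(T,jA_T)$ generates $\lambda j$-jets at $t$ along the leaf of $\cH$.
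\end{lemma}

\begin{proof}
We may assume that the rank $h$ of $\cH$ is positive. Choose a plaque $\Lambda$, isomorphic to a ball, through a very general point of an affine chart. No positive-dimensional algebraic germ in $\Lambda$ passes through a very general point of $\Lambda$. Let $V_j\subset\cO(\Lambda)$ be the space of restrictions of polynomials of degree $\le j$.

Let $\mathcal P_{j,k}$ be the space of $Q(t,z)\in\cO(\Lambda)\otimes V_j$ which vanish to order $\ge k$ along the diagonal. Let $\mathcal B\subset\Lambda\times\Lambda$ be the common zero set of all the $\mathcal P_{j,\lambda j}$. Fix a very general $t\in\Lambda$. By Cartan's Theorem A, each element of $V_j$ of order $\ge k$ at $t$ is $Q(t,\cdot)$ for some $Q\in\mathcal P_{j,k}$. We claim that $t$ is isolated in the fiber $\mathcal B_t$.

Otherwise let $Z$ be a component of the germ $(\mathcal B_t,t)$ of dimension $b\ge1$. It lies in a component $\mathcal B'$ of $\mathcal B$ which contains the diagonal, because $t$ is very general. So $\mathcal B'$ dominates the second factor, and the derivations in $t$ span its normal space at a general point. If $Q\in\mathcal P_{j,(\lambda+1)j}$, then its $t$-derivatives of order $\le j$ lie in $\mathcal P_{j,\lambda j}$. Hence $Q$ has multiplicity $>j$ along $\mathcal B'$. Let $(R,\fm)$ be the localization of $\cO_{\Lambda,t}$ at $Z$. We have shown that every element of $V_j$ of order $\ge(\lambda+1)j$ at $t$ lies in $\fm^j$. So the image of $V_j$ in $R/\fm^j$ has dimension $O(j^h)$.

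On the other hand, $\mathcal B_t$ is cut out by polynomials. So there are polynomials $y_1,\dots,y_{h-b}$ which form a system of parameters of $R$. Since $Z$ is not algebraic, $V_{\lfloor j/2\rfloor}$ contains at least $j^{b+1}/C$ elements which are linearly independent on $Z$. Multiply them by the monomials $y^\alpha$ with $|\alpha|<k=\lfloor j/C\rfloor$. The products are independent modulo $(y)^k$, because $y$ is a regular sequence. For large $C$ they lie in $V_j$, and $\fm^j\subset(y)^k$. Their number grows like $j^{h+1}$, a contradiction. This proves the claim.

After taking powers, we find $j$ and finitely many elements of $V_j$ which generate an $\fm_t$-primary ideal $\mathfrak q\subset\fm_t^{\lambda j}$. Choose $j_0$ such that $V_{j_0}$ surjects onto $\cO_{\Lambda,t}/\mathfrak q$. Then $V_{ij+j_0}$ surjects onto $\cO_{\Lambda,t}/\mathfrak q^{i+1}$ for all $i$. Since $\lambda$ is arbitrary and jet generation is a Zariski open condition, the lemma follows.
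\end{proof}

\begin{definition}\label{def:big}
A $\Q$-divisor $P$ on $X$ is \emph{leafwise big} if there are a resolution $\pi:Y\to X$, on which the algebraic part of $\cF$ is a morphism $p:Y\to T$, and a nef $\Q$-divisor $P_1$ on $Y$, such that $P_1$ is big on the general fiber of $p$ and $P-\pi_*P_1$ is pseudo-effective.
\end{definition}

If $\cF$ is purely transcendental, then $P=0$ is leafwise big. The next proposition is the central estimate. It uses leafwise Wronskians, as do \cite{Per01,Ete21}. The essential point is that its constant depends neither on $\epsilon$ nor on $y$.

\begin{proposition}\label{prop:wronsk}
Let $P$ and $Y$ be as in Definition~\ref{def:big}, and let $A$ be ample on $X$. There is a constant $C$ with the following property. Let $\epsilon\in(0,1]$ be rational, and let $m$ be sufficiently large and divisible. For every $y\in Y$ there is a vector space of germs at $y$ of the form
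\[
\sum a_j(g)s_j,\qquad s_j\in H^0(X,m(P+\epsilon A)),
\]
with $g$ a chart at $\pi(y)$ and $a_j$ holomorphic, which has dimension at least $m^n/C$, and whose nonzero elements have order at most $Cm$ at $y$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a very general fiber of $p$. Fix $\tau>0$ smaller than the Seshadri constant of $P_1|_\Phi$ at a very general point; take $\tau=1$ if $\Phi$ is a point. Put $k=\lfloor\tau m\rfloor$. By the negativity lemma, $\pi^*P-P_1$ is pseudo-effective. So
\[
\pi^*(P+\epsilon A)\sim_\Q(P_1+A_Y)+p^*A_T+G
\]
with $A_Y$ and $A_T$ small and ample, and $G\ge0$. By Serre vanishing, $m(P_1+A_Y)$ generates $k$-jets along $\Phi$ at a very general point. By Lemma~\ref{lem:jets}, $mA_T$ generates $k$-jets along the leaf in $T$. Taking products, we see that $D=m\pi^*(P+\epsilon A)$ generates $k$-jets along the leaf of $\cF_Y$.

On the regular locus of $\cF_Y$, the bundle of leafwise $k$-jets of $D$ has rank $\rho=\binom{k+r}{r}$. Choose sections $s_1,\dots,s_\rho$ which generate it at a general point. Their determinant extends to a nonzero section
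\[
\mathrm{Wr}\in H^0\Big(Y,\ \rho D+\frac{\rho k}{r+1}K_{\cF_Y}\Big).
\]
This divisor has degree at most $C\rho m$, with $C$ independent of $\epsilon$. Hence $\ord_y\mathrm{Wr}\le C\rho m$ for every $y\in Y$.

Cover $Y$ by finitely many open sets, each relatively compact in one carrying the pullback of a chart $g$ and functions $x_1,\dots,x_r$ such that the Jacobian of $(x,g)$ is not identically zero. The dual derivations $\partial_x$ and $\partial_g$ have this Jacobian as a common denominator. So each of them lowers $\ord_y$ by at most a constant $C$. Since $dx_1\wedge\dots\wedge dx_r$ is a holomorphic section of $K_{\cF_Y}$, the function $w=\det(\partial_x^\beta s_j)_{|\beta|\le k}$ satisfies $\ord_yw\le\ord_y\mathrm{Wr}$.

Put $\rho'=\binom{k+q}{q}$, and consider the $\rho\rho'$ germs $g^\gamma s_j$ with $|\gamma|\le k$. We have
\[
\det\big(\partial_g^\alpha\partial_x^\beta(g^\gamma s_j)\big)_{|\alpha|,|\beta|\le k}=c\,w^{\rho'}
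\]
for a constant $c\ne0$. To check this at a point where $g=g_0$, replace $g^\gamma$ by $(g-g_0)^\gamma$; the matrix becomes block triangular. In particular, these germs are linearly independent. Choose a basis $\{\varphi_l\}$ of their span compatible with the filtration by $\ord_y$. Computing the determinant in this basis gives
\[
\sum_l(\ord_y\varphi_l-2kC)\le\rho'\ord_yw\le C\rho\rho'm .
\]
So the average of the $\ord_y\varphi_l$ is at most $Cm$, after increasing $C$. At least half of them are at most $2Cm$, and the corresponding $\varphi_l$ span the required space.
\end{proof}

\section{The algebraic part}\label{sec:alg}

In this section $K$ is pseudo-effective. Our goal is the following statement.

\begin{proposition}\label{prop:P}
Let $A$ be ample. There are a leafwise big divisor $P$ and an effective divisor $G$ on $X$ such that, for all large rational $t$, the divisor $tK+A-P$ is $\Q$-effective and
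\[
\sigma_v(tK+A-P)\le\sigma_v(tK+A)+v(G)\qquad\text{for all }v.
\]
\end{proposition}

If $\cF$ is purely transcendental, we may take $P=G=0$. In general, take $\pi:X'\to X$ as in Lemma~\ref{lem:res}, such that the algebraic part is a morphism $p:X'\to T$ with general fiber $\Phi$. Put $K'=K_{\cF'}+B'$ and $A'=\pi^*A$. The divisor $K'|_\Phi=K_\Phi+B'|_\Phi$ is pseudo-effective, so it has a good minimal model by Theorem~\ref{thm:good}. We may assume that $p$ factors through a model $f:X'\to Z$ of the Iitaka fibration of $K'$ over $T$. Then $\cF'=f^{-1}\cF_Z$, and the algebraic part of $\cF_Z$ is $Z\to T$.

\begin{lemma}\label{lem:nef}
There is a nef $\Q$-divisor $P_1$ on a resolution of $X$ such that $K$ minus the pushforward of $P_1$ is pseudo-effective, and such that $P_1|_\Phi$ is semiample and defines the Iitaka fibration of $K'|_\Phi$.
\end{lemma}

\begin{proof}
By \cite{AK00}, after modifying $T$ there is an equidimensional toroidal $\Q$-factorial model $p_1:Y_1\to T$ of $(X',B')$, with the same generic fiber. Let $\Sigma$ be the toroidal boundary of $T$, let $B_1$ be the horizontal part of the transform of $B'$, and let $\cG$ be the foliation induced by $p_1$. Then $(Y_1,\cG,B_1)$ is lc. Over $T$, the divisor $K_\cG+B_1$ is $\Q$-linearly equivalent to the klt adjoint divisor
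\[
K_{Y_1}+B_1+(p_1^*\Sigma)_{\rm red}-\epsilon p_1^*\Sigma .
\]
Take a good minimal model over $T$. By the cone theorem for algebraically integrable foliations \cite[Theorem 3.9]{ACSS21}, a $(K_\cG+B_1)$-negative extremal ray on this model would be spanned by a curve tangent to $\cG$, hence contracted in $T$. So $K_\cG+B_1$ is nef there. Let $P_1$ be its pullback to a common resolution. The pushforward of $P_1$ to $X$ is at most $K_{\cF_a}+B$, and $K_\cF-K_{\cF_a}$ is pseudo-effective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:P}]
The function $t\mapsto\sigma_v(tK+A)$ is convex, nonnegative and zero at $t=0$, so it is nondecreasing. If $f$ is birational, Lemma~\ref{lem:nef} shows that $P=K$ works. It remains to find sections along the fibers of $f$. We may replace $A$ by a multiple.

\emph{Step 1. The generic fiber.} Let $k=\C(Z)$. The generic log fiber of $f$ has Kodaira dimension zero, so it has a minimal model $\Phi_1$ with torsion log canonical class. Let $S$ be the section ring of the pushforward of $A'$ to $\Phi_1$. By \cite{BCHM10}, we may assume that $S$ is generated in degree one. Then $\Phi_0=\Proj S$ carries a klt Calabi--Yau pair $(\Phi_0,B_0)$.

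By \cite[Theorem 3.3]{Amb05}, there are a finite extension $\bar k/k$ and a subfield $\C(Z^!)\subset\bar k$ such that $(\Phi_0,B_0)_{\bar k}$ is defined over $\C(Z^!)$. Moreover, the moduli b-divisor on $Z^!$ is big and pulls back to that of $f$. The group $\operatorname{Aut}^0(\Phi_0,B_0)$ is an abelian variety of dimension $h^1(\cO_{\Phi_0})$ \cite{Amb05,Xu20}. So it acts transitively on each algebraic equivalence class of ample line bundles. After enlarging both fields by finite extensions, we may therefore assume that the polarization is also defined over $\C(Z^!)$, and that $\bar k/k$ is Galois.

Thus $S\otimes_k\bar k=S^!\otimes_R\bar k$, where $R$ is the coordinate ring of an affine open subset of $Z^!$. Shrink this subset so that the geometric fibers of $S^!$ are domains and define klt Calabi--Yau pairs. We may also assume that the ideal of $S^!$, in a basis of $S^!_1$, has a monic Gr\"obner basis over $R$. The standard monomials $e_\alpha$ of degree $m$ then form an $R$-basis of $S^!_m$.

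\emph{Step 2. The canonical bundle formula.} Modify $Z$ and $X'$ without changing the generic fiber. We may assume that $Z$ is smooth, that every $f$-exceptional divisor is $\pi$-exceptional, and that the moduli part $M$ descends to $Z$ and is nef \cite{Amb05}. We may also assume that the normalization $\bar Z$ of $Z$ in $\bar k$ is \'etale, and $(X',B')$ is log smooth, over the complement of an snc divisor $\Sigma$, with $B'+f^*\Sigma$ having snc support. In particular, $\bar Z$ is $\Q$-factorial.

Choose $K'$ in its $\Q$-linear equivalence class so that it is effective on the generic fiber. Let $L$ be the largest $\Q$-divisor on $Z$ with $K'\ge f^*L$ over the points of codimension one. After adding effective $\pi$-exceptional divisors to $K'$, we have
\[
K'=f^*L+E\sim_\Q\pi^*K+E_0 .
\]
Here $E\ge0$ contains all $f$-exceptional divisors, and $E_0\ge0$ is $\pi$-exceptional. Each prime divisor $D\subset Z$ is dominated by a component $V_D$ of $f^*D$ which is not in $\Supp E$.

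Let $\omega$ be a nonzero log pluricanonical form on the generic fiber, normalized to degree one. For a divisor $V$ over $X'$ dominating $D$ with multiplicity $m_V$, put
\[
o(V)=\frac{1+\ord_V\omega}{m_V}-1,
\]
where $\omega$ is viewed as a rational relative canonical form. The minimum of $o$ is attained on $X'$, and it is the coefficient of $D$ in $M$. Let $b_V$ be the coefficient of $V$ in $B'$. Put $\beta_V=0$ if $D$ is $\cF_Z$-invariant, and $\beta_V=1-(1-b_V)/m_V$ otherwise. Over the points of codimension one,
\[
K_{\cF'}=K_{X'/Z}+f^*K_{\cF_Z}-\sum_{D\text{ invariant}}\big(f^*D-(f^*D)_{\rm red}\big).
\]
So $V$ has coefficient $m_V(o(V)+\beta_V)$ in $K'-f^*K_{\cF_Z}$. It follows that
\[
L\sim_\Q K_{\cF_Z}+\Delta_Z+M,
\]
where $\Delta_Z$ is supported on $\Sigma$ and has coefficients in $[0,1)$. If $D\not\subset\Supp\Delta_Z$, then every choice of $V_D$ minimizes $o$.

Let $\Xi$ be the reduced divisor on $Z$ formed by $\Supp\Delta_Z$ and the images of the poles on $\bar Z$ of finitely many generators of $R$. By the bigness in Step 1, $\Delta_Z+M-\epsilon\,\Xi$ is pseudo-effective for small $\epsilon>0$. The divisor $L$ is big on the general fiber of $Z\to T$. So $L-\epsilon(\Delta_Z+M)$ is pseudo-effective by Lemma~\ref{lem:CP}. Hence
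\begin{equation}\label{eq:dom}
CL-\Xi\ \text{ is pseudo-effective for large }C.
\end{equation}

\emph{Step 3. Coefficients of sections.} Let $\bar X$ be the normalization of $X'$ in $\C(X)\otimes_k\bar k$, with its map $\bar f:\bar X\to\bar Z$. We use the same letters for pullbacks to these covers. Let $w=\ord_{\bar D}$ for a prime divisor $\bar D\subset\bar Z$ over $D$. Let $V\subset\bar X$ be a divisor over both $V_D$ and $\bar D$. Write $s\in S_m\otimes\bar k$ as $s=\sum c_\alpha e_\alpha$ with $c_\alpha\in\bar k$, and view it as a rational section of $mA'$.

Suppose that $D\not\subset\Xi$. Then $R\subset\cO_w$, and the special log fiber of $\Proj(S^!\otimes_R\cO_w)$ is klt. By inversion of adjunction, this fiber is the only divisor over $\bar D$ minimizing $o$. Base change only rescales $o$, so this divisor is $V$. In particular, $V_D$ is the only component over $D$ outside $\Supp E$. Since the special fiber of $S^!$ is a domain, there is a number $\mu_{\bar D}$ with
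\begin{equation}\label{eq:good}
\ord_V(s)/m_V=\min_\alpha w(c_\alpha)+m\mu_{\bar D}.
\end{equation}
Only finitely many of these numbers are nonzero. Put $\mu=\sum\mu_{\bar D}\bar D$.

For the finitely many $\bar D$ over $\Xi$, we have instead
\begin{equation}\label{eq:bad}
\ord_V(s)/m_V\le\min_\alpha w(c_\alpha)+Cm .
\end{equation}
To see this, let $\mathcal S$ be the $\cO_w$-algebra generated by the basis of $S^!_1$. Rescale $s$ so that it lies in $\mathcal S$ but not in $\fm_w\mathcal S$. It then has order $m$ at the graded maximal ideal of the domain $\mathcal S$, so Izumi's theorem \cite{Ree89} gives $\ord_V(s)\le Cm$. Next, choose an integral weight which selects the leading terms of the Gr\"obner basis. Each reduction step lowers this weight, so a chain of reductions in degree $m$ has length at most $Cm$. Hence $w(c_\alpha)\ge-Cm$, which proves \eqref{eq:bad}.

\emph{Step 4. Conclusion.} For large $C$ and a fixed effective Cartier divisor $G'$, we obtain the following statements on $\bar X$.
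\begin{enumerate}
\item[(a)] For all rational $t\ge0$, the divisor $tK'+\bar f^*(\mu+C\Xi)$ is $\Q$-effective, and for all $v$,
\[
\sigma_v\big(tK'+\bar f^*(\mu+C\Xi)\big)\le\sigma_v(tK'+A')+v(G').
\]
\item[(b)] A multiple of $A'-\bar f^*\mu+C(E+\bar f^*\Xi)$ defines a map which is generically finite on the generic fiber of $\bar f$.
\end{enumerate}

For (a), a section $s$ of $m(tK'+A')$ on $X'$ defines an element $\sum c_\alpha e_\alpha$ of $S_m$. Since $V_D\not\subset\Supp E$, \eqref{eq:good} and \eqref{eq:bad} show that each $c_\alpha$ is a section of $m(tL+\mu+C\Xi)$. So it is a section of $m(tK'+\bar f^*(\mu+C\Xi))$. The $e_\alpha$ are products of $m$ functions from a fixed finite set. Hence one of the sections $c_\alpha$ has order at most $v(s)+mv(G')$ along $v$.

For (b), use the basis of $S^!_1$. By \eqref{eq:good}, its elements are regular sections of $A'-\bar f^*\mu$ along $V_D$ for $D\not\subset\Xi$. All other vertical divisors lie in $\Supp(E+\bar f^*\Xi)$. The horizontal poles are contracted on $\Phi_1$, so they lie in $\Supp E$.

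Both statements hold for every Galois conjugate of $\mu$, hence for their average $\mu_0$, which is a $\Q$-divisor on $Z$. They then descend to $X'$, because a section ring on $\bar X$ is integral over its ring of invariants. For large $C'$, put
\begin{align*}
P'&=A'-f^*(\mu_0+C\Xi)+C'K'\\
&=\big[A'-f^*\mu_0+C(E+f^*\Xi)\big]+K'+\big[(C'-C-1)K'+Cf^*(L-2\Xi)\big],
\end{align*}
and let $P=\pi_*P'$. The last bracket is pseudo-effective by \eqref{eq:dom}. Add the mobile part of the system in (b) to the divisor $P_1$ of Lemma~\ref{lem:nef}. On a common resolution, the sum is nef and is big on $\Phi$. So $P$ is leafwise big.

Finally, $tK'+A'-P'=(t-C')K'+f^*(\mu_0+C\Xi)$. Apply (a) with $t-C'$ in place of $t$, and push forward to $X$. The term $(t-C')v(E_0)$ occurs on both sides and cancels. The other exceptional terms do not depend on $t$. So there is a fixed $G$ with
\[
\sigma_v(tK+A-P)\le\sigma_v((t-C')K+A)+v(G)\le\sigma_v(tK+A)+v(G).\qedhere
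\]
\end{proof}

\section{Proof of the main theorems}

Fix a leafwise big divisor $P$ and a resolution $\pi:Y\to X$ as in Definition~\ref{def:big}. Let $X\dashrightarrow X'$ be any finite sequence of divisorial contractions and flips of a $K$-MMP, and write $a'(v)$ for the log discrepancy with respect to $(X',B)$. These are steps of a $(K_X+B)$-MMP, and $(X,B)$ is klt. So there is an integer $C_0$, independent of $X'$, with
\begin{equation}\label{eq:ld}
a_Y(v)\le C_0\,a_{X,B}(v)\le C_0\,a'(v).
\end{equation}

\begin{lemma}\label{lem:vol}
There is a constant $C$, independent of $X'$, with the following property. Let $v$ be centered at a closed point $x\in X'$, and let $D$ be a $\Q$-divisor on $X$ such that $D-P$ is $\Q$-effective. If $\theta\ge0$ and $\sigma_v(D-P)-e_v(D)\le\theta$, then
\[
\vol(v)\ge\frac{1}{C\,(\theta+a_Y(v))^n}.
\]
\end{lemma}

\begin{proof}
Realize $v$ as a divisor on a common resolution of $Y$ and all the steps. Choose a point $\tilde y$ on this divisor, with image $y\in Y$. By Proposition~\ref{prop:preserve}, there are charts $g$ at $\pi(y)$ and $g'$ at $x$ with the same pullback near $\tilde y$.

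Choose $\epsilon>0$ with $\epsilon|e_v(A)|\le1$. For $m$ large and divisible, choose $s_0\in H^0(X,m(D-P))$ with $v(s_0)\le m(\sigma_v(D-P)+1)$. Multiply the space given by Proposition~\ref{prop:wronsk} by $s_0$. The products $s_0s_j$ are global sections of $m(D+\epsilon A)$, so they push forward to sections $s_j'$ on $X'$. Hence each germ $\sum a_j(g)s_0s_j$ corresponds to the germ $\sum a_j(g')s_j'$ at $x$. If the germ is nonzero, then \eqref{eq:izumi} shows that the latter has order along $v$ at most
\[
m(\sigma_v(D-P)+1)+Cm\,a_Y(v)-m\,e_v(D+\epsilon A)\le Cm(\theta+a_Y(v)),
\]
after increasing $C$. Trivialize $m(D+\epsilon A)$ at $x$. The valuation ideals of $v$ are $\fm_x$-primary, so their colengths may be computed with analytic germs. Thus the ideal of functions of order $>Cm(\theta+a_Y(v))$ has colength at least $m^n/C$. Let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
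The MMP exists by Propositions~\ref{prop:cone} and~\ref{prop:preserve}, and the fibers of its contractions are tangent by Proposition~\ref{prop:tangent}. It remains to prove termination. Suppose that the MMP is infinite. By Proposition~\ref{prop:finite}, $t_i\to\infty$. In particular, $K$ is pseudo-effective. Put $\phi_v(t)=\sigma_v(D_t)$.

We first bound the Cartier indices. Take $P$ and $G$ from Proposition~\ref{prop:P}. For large $i$, apply Lemma~\ref{lem:vol} to $X'=X_i$ and $D=D_{t_i}$. Since $D$ is nef and big on $X_i$, we have $e_v(D)=\phi_v(t_i)$. So we may take $\theta=v(G)\le Ca_Y(v)$. By \eqref{eq:ld}, the local volumes of $(X_i,B)$ have a positive lower bound independent of $i$. Hence there is an integer $I>0$ such that $IK$ is Cartier on every $X_i$.

Put $b=2nI$ and $m=3bC_0$. The ideals $\cJ(\|m\pi^*D_t/t\|)$ on $Y$ decrease as $t\ge1$ increases. By Nadel vanishing and Castelnuovo--Mumford regularity, they all become globally generated after twisting by one fixed line bundle. So they are constant for large $t$, as in \cite{Hac04}. Fix $t=t_i$ in this range. By \eqref{eq:mult}, for all $v$ and all $t'\ge t$,
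\[
\frac{\phi_v(t')}{t'}\le\frac{\phi_v(t)}{t}+\frac{a_Y(v)}{m}.
\]
Since $\phi_v$ is convex, the right side bounds all its slopes. For the map $X\dashrightarrow X_i$ we have $e_v(A)\le0$ and $e_v(D_t)=\phi_v(t)$, so $e_v(K)\ge\phi_v(t)/t$. Therefore
\[
\phi_v(t+b)-e_v(D_{t+b})=\phi_v(t+b)-\phi_v(t)-b\,e_v(K)\le\frac{a_Y(v)}{3C_0}.
\]

Apply the remark after \eqref{eq:mult} to $3C_0D_{t+b}$. It gives $0\le\Delta\sim_\Q D_{t+b}$ on $X$ with $v(\Delta)\le\phi_v(t+b)+a_Y(v)/(3C_0)$ for all $v$. By \eqref{eq:ld}, its pushforward $\Delta_i$ to $X_i$ satisfies
\[
v(\Delta_i)=v(\Delta)-e_v(D_{t+b})\le\tfrac23\,a'(v).
\]
Thus $(X_i,B+\Delta_i)$ is klt. Both $N$ and $D_t$ are trivial on $R_i$, so $K_{X_i}+B+\Delta_i$ agrees with $(b+1)K$ on this ray. By \cite{Kaw91}, $R_i$ contains a curve $C$ with
\[
0<-(b+1)K\cdot C\le2n .
\]
But $-K\cdot C\ge1/I$ and $b=2nI$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
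Since $\cF$ is purely transcendental, $P=0$ is leafwise big. Apply Lemma~\ref{lem:vol} with $D=0$ and $\theta=0$. By \eqref{eq:ld}, we get $a'(v)^n\vol(v)\ge1/C$ for every valuation centered at a closed point of $X'$, with $C$ independent of $X'$. So all local Cartier indices on $X'$ are at most $Cn^n$, and we may take $I=\lceil Cn^n\rceil!$.
\end{proof}

\end{document}
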